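\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tail}{\operatorname{tail}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Longest Common Substring and List Disjointness:\\ Exact, Small, and Subquadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Longest common substring (LCS) is the problem of finding a longest string that occurs in both of two read-only strings of total length $n$. With $s$ words of working space it can be solved in $\cO(n^2/s)$ time [Kociumaka et al., ESA 2014], and it has been open whether this trade-off can be beaten in the worst case. Even for \emph{list disjointness}, which only asks whether the strings share a letter, no $n^{2-\Omega(1)}$-time, $n^{o(1)}$-space algorithm was known [Bansal et al., STOC 2017; Chen et al., SODA 2022]. We resolve both questions. In polylogarithmic space, we solve list disjointness in $\tO(n^{2-1/45})$ time and LCS in $\tO(n^{2-1/46})$ time. With $\tO(s)$ words, for any $s\in[1,n]$, we solve LCS in $\tO(n\,(n/s)^{1-1/181})$ time. The algorithms are Las Vegas, work on every input, and use no random oracle. They rest on a new method for counting exactly the pairs of equal entries of two arrays. We count with fingerprints that are far too short, and design the fingerprints so that all false matches can be listed and subtracted.
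\end{abstract}

\section{Introduction}

Let $S_1$ and $S_2$ be strings of total length $n$ over an integer alphabet. The \emph{longest common substring} (LCS) problem asks for a longest string occurring in both; we denote its length by $L$. Deciding whether $L\geq 1$ is the \emph{list disjointness} problem. The suffix tree solves both in $\cO(n)$ time and space~\cite{Wei,Far}.

When the input is read-only and only $s\ll n$ words are available, the standard tool is \emph{sparse suffix sorting}: one samples few suffixes and sorts only those. Ayad et al.~\cite{ALPV}, who gave simple and practical algorithms for this task, name sublinear-space string algorithms~\cite{BGKK,BFGP} among its applications. Sparse suffix sorting can be done in linear time and optimal space~\cite{GK,BGP}, but the worst-case time-space product of LCS has remained quadratic ($\tO$ hides factors polylogarithmic in $n$):
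\begin{itemize}
\item Starikovskaya and Vildh{\o}j~\cite{SV} gave an $\tO(n^2/s)$-time, $\cO(s)$-space algorithm for $s\geq n^{2/3}$.
\item Kociumaka et al.~\cite{KSV} achieved $\cO(n^2/s)$ time and $\cO(s)$ space for all $s\in[1,n]$.
\item Ben-Nun et al.~\cite{BGKK} used sparse suffix sorting to achieve $\tO(n^2/(Ls)+n)$ time and $\cO(s)$ space. This is a polynomial improvement only if $L$ is polynomially large.
\end{itemize}

A second line of work starts from \emph{element distinctness}, which asks whether a single array has a repeated value. Deterministic comparison-based algorithms need time-space product $n^{2-o(1)}$ for it~\cite{Yao}, but collision search in the style of Pollard's rho method does better:
\begin{itemize}
\item Beame et al.~\cite{BCM} solved element distinctness in $\tO(n^{3/2}/\sqrt{s})$ time and $\tO(s)$ space, given a random oracle.
\item Bansal et al.~\cite{BGNV} solved list disjointness in $\tO(n\sqrt{p})$ time and polylogarithmic space, given a random oracle. Here $p$ bounds the sum of the squared frequencies of the values in each list, so $p=\Theta(n^2)$ in the worst case.
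\item Chen et al.~\cite{CJWW} removed the random oracle in polylogarithmic space. Lyu and Zhu~\cite{LZ} removed it for every $s$, for element distinctness and for intersecting two lists \emph{without repetitions}.
\end{itemize}

\paragraph{Motivation.}
Bernardini et al.~\cite{BFGP} call it ``a big open problem'' whether LCS can be solved asymptotically faster than $\cO(n^2/s)$ in $\cO(s)$ space. Bansal et al.~\cite{BGNV} and Chen et al.~\cite[Section~1.3]{CJWW} ask whether list disjointness can be decided in $n^{2-\Omega(1)}$ time and $n^{o(1)}$ space, even with a random oracle. The obstacle is repetition. Collision search keeps finding equal values inside one list, and these say nothing about the other list. Setting the frequent values aside does not help. If the $i$th most frequent value occurs about $n/(i\log n)$ times, then $p$ stays within a polylogarithmic factor of $n^2$ after any polylogarithmic number of values is removed.

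\paragraph{Our Results.}
We work in the word RAM model with $\Theta(\log n)$-bit words. The input is read-only, its letters are integers bounded by $n^{\cO(1)}$, and space means working space in words. Random bits that are to be reused must be stored. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, for any chosen constant $c$. A \emph{Las Vegas} algorithm is always correct and meets its time bound w.h.p.\ and in expectation. We answer both questions positively:
\begin{enumerate}
\item \textsc{Main-Algo} computes w.h.p.\ the exact number of pairs $(i,j)$ with $X[i]=Y[j]$, for any two arrays $X,Y$ of length $n$, in $\tO(n^{2-1/45})$ time and $\tO(1)$ words (Theorem~\ref{thm:main}). It never undercounts, so it yields a Las Vegas algorithm for list disjointness with the same bounds (Theorem~\ref{thm:ld}).
\item \textsc{Parameterized-Algo} does the same in $\tO(n\,(n/s)^{1-1/180})$ time and $\tO(s)$ words, for any $s\in[1,n]$ (Theorem~\ref{thm:param}).
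\item LCS has a Las Vegas algorithm using $\tO(n^{2-1/46})$ time and $\tO(1)$ words, and one using $\tO(n\,(n/s)^{1-1/181})$ time and $\tO(s)$ words (Theorem~\ref{thm:lcs}). After rescaling $s$, this gives $o(n^2/s)$ time in $\cO(s)$ words whenever $\log^C n\leq s\leq n/\log^C n$, for some constant $C$. The gain is polynomial if also $s\leq n^{1-\Omega(1)}$.
\end{enumerate}
We also obtain polylogarithmic-space algorithms that beat exhaustive search polynomially for the exact second frequency moment and for worst-case $k$-SUM (Corollary~\ref{cor}). The results are theoretical: the hidden constants are very large, and we do not claim that the exponents are optimal.

Collision search~\cite{BCM,CJWW,LZ} is used as a black box. Counting under a lossy hash function and subtracting the false positives is also a known pattern (see, e.g.,~\cite{CDXZ}), akin to writing a matrix as low-rank plus sparse~\cite{AW}. The new ingredient is a hash function that depends on the \emph{positions} of the two entries being compared. Its false positives are collisions between keys that rarely repeat, however repetitive the input is.

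Section~\ref{sec:prel} collects the tools. Sections~\ref{sec:main} and~\ref{sec:param} give the two counting algorithms, and Section~\ref{sec:lcs} applies them to list disjointness and LCS.

\section{Preliminaries}\label{sec:prel}

Arrays are indexed from $0$. An entry is either a non-negative $\cO(\log n)$-bit integer or \emph{blank}. A blank is equal to nothing, not even to another blank. An array is \emph{implicit} if its entries are recomputed whenever they are accessed. We write
\[M(X,Y)=|\{(i,j): X[i]=Y[j]\}|.\]
An algorithm \emph{counts from above} if it always returns a value in $[M(X,Y),\infty]$ and returns $M(X,Y)$ w.h.p. A field of size $2^e=n^{\cO(1)}$ can be constructed, and its operations performed, in $\tO(1)$ time and space~\cite{Sho}.

\paragraph{Karp-Rabin Fingerprints.}
For a sufficiently large prime $P=n^{\cO(1)}$ and a random $x\in[0,P)$, the fingerprint of a string $W$ is $\sum_{k}W[k]\,x^{|W|-1-k}\bmod P$~\cite{KR}. W.h.p., distinct substrings of the input of equal length get distinct fingerprints. The fingerprints of $\ell$ consecutive length-$\ell$ fragments can be generated in $\cO(\ell)$ time using $\cO(1)$ words.

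\paragraph{Listing Equal Pairs.}
We use the set intersection algorithm of Lyu and Zhu, which builds on~\cite{BCM,CJWW}.

\begin{lemma}[\cite{LZ}]\label{lem:lz}
Let two read-only arrays of $m$ integers from $[0,m^{\cO(1)}]$ be given, neither containing a repeated value, and let $s\in[1,m]$. There is a Monte Carlo algorithm using $\tO(m^{3/2}/\sqrt{s})$ time and $\tO(s)$ words that w.h.p.\ prints exactly the values common to both arrays, in arbitrary order and possibly more than once.
\end{lemma}

We always apply it with $m=n^{\Omega(1)}$, so polynomial bounds and high probability mean the same for $m$ and for $n$. We need a version that allows repeated values and reports nothing twice. An \emph{equal pair} of an array $Z$ is a pair $i<j$ with $Z[i]=Z[j]$.

\begin{lemma}\label{lem:list}
Let $Z$ be an array of length $m=n^{\Omega(1)}$ with $c$ equal pairs, and let $s\in[1,m]$. There is an algorithm \textsc{List-Pairs}$(Z,s)$ that uses $\tO(s)$ words and reports only equal pairs, each at most once. W.h.p.\ it \emph{succeeds}: it reports all of them in $\tO((1+c/s)\,m^{3/2}/\sqrt{s})$ time.
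\end{lemma}
\begin{proof}
Pad $Z$ with blanks so that $m$ is a power of two. We work in phases. A phase is given a threshold $\theta$, initially $-1$. It finds the set $V$ of the $s$ smallest repeated values above $\theta$, or all of them if there are fewer.

Start with $V=\emptyset$. Call a value $v$ \emph{live} if $v>\theta$, $v\notin V$, and either $|V|<s$ or $v<\max V$. Process the dyadic intervals of $[0,m)$ by increasing length. We maintain that no live value repeats inside a processed interval. To process an interval, apply Lemma~\ref{lem:lz} to its two halves, with each blank or non-live entry replaced by a dummy value unique to its position. Keep the $s$ smallest distinct live values printed in a buffer. After the call, replace $V$ by the $s$ smallest values in the union of $V$ and the buffer. No printed value is live any more, and a non-live value never becomes live during the phase, so the invariant holds. Once $[0,m)$ is processed, no repeated value is live, and hence $V$ is the required set.

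For intervals of length $m'\leq\max\{2s,\sqrt m\}$ we do not call Lemma~\ref{lem:lz}. We load $s$ entries of one half at a time and scan the other half, in $\tO(m'+m'^2/s)$ time. Summing over all intervals, finding $V$ takes $\tO(m^{3/2}/\sqrt s)$ time.

Next, load the positions holding a value of $V$ into a search tree, $s$ at a time. For each load, scan $Z$ and report the equal pairs whose smaller position is loaded. If $|V|<s$, stop. Otherwise set $\theta=\max V$ and start a new phase.

The sets $V$ of different phases are disjoint even if Lemma~\ref{lem:lz} errs, so every reported pair is an equal pair and is reported once. Suppose it never errs. There are at most $c$ repeated values, occupying at most $2c$ positions, so there are $\cO(1+c/s)$ phases and loads. Each load takes $\tO(m)$ time plus $\tO(1)$ per reported pair. Since $s\leq m$, the bound follows.
\end{proof}

\section{Main Algorithm}\label{sec:main}

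\paragraph{Overview.}
If the values come from a universe much smaller than $n$, then $M(X,Y)$ is easy to compute: for each value, count its occurrences in both arrays and multiply. Ordinary hashing, however, needs a universe of size about $n^2$ to avoid false matches. We start from such a hash function and shorten its output over a constant number of \emph{levels}, until direct counting is cheap. Each level creates false matches, which we list with Lemma~\ref{lem:list} and subtract.

To make the listing fast, every position gets a vector called its \emph{salt}. When entries with hash values $x,y$ and salts $\alpha,\beta$ are compared, we shorten $x$ and $y$ by projecting along $\alpha-\beta$. A new false match then satisfies $x-y=t(\alpha-\beta)$ for some scalar $t\neq0$, that is,
\[x-t\alpha=y-t\beta .\]
For fixed $t$, each side is a key that depends on one entry only. Equal values with different salts get \emph{different} keys, so the repetitions of the input do not disturb the collision search.

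\subsection{Shortening the Hash Values}

Fix the chunk length $r=4$, the number of levels $R=6$, and the exponent $\nu=45$. Let $q\geq2$ be the smallest power of two with $N:=q^{\nu}/2^R\geq n$, and pad $X$ and $Y$ with blanks to length $N=\cO(n)$. Let $\F$ be the field of size $q$, and let $K=q^r/2$.

\paragraph{Salts.}
Split $\F^r$ into two halves by its first bit, and number the $K$ vectors in each half by their remaining bits. For $k\in[1,R]$ and an index $i$, let $\sigma_k(i)=\lfloor i/K^{k-1}\rfloor\bmod K$. The level-$k$ salt of $X[i]$, denoted by $\alpha_k(i)$, is vector number $\sigma_k(i)$ of the first half. The level-$k$ salt of $Y[j]$, denoted by $\beta_k(j)$, is vector number $\sigma_k(j)$ of the second half. Thus
\[d_k(i,j):=\alpha_k(i)-\beta_k(j)\neq0 .\]

\paragraph{Projections.}
Let $d\in\F^r$ be non-zero, with first non-zero coordinate $d_e$. For $z\in\F^r$, let $\pi_d(z)$ be the vector $z-(z_e/d_e)\,d$ with coordinate $e$ deleted. The map $\pi_d:\F^r\to\F^{r-1}$ is linear and onto, and its kernel consists of the multiples of $d$.

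We cut a vector $w\in\F^D$ into $g=\lfloor D/r\rfloor-1$ \emph{chunks} $w^{(1)},\ldots,w^{(g)}\in\F^r$ and a remainder $\tail(w)$, which has at least $r$ coordinates. Define
\[\Pi_d(w)=\big(\pi_d(w^{(1)}),\ldots,\pi_d(w^{(g)}),\tail(w)\big)\in\F^{D-g}.\]
This map is also linear and onto. Put $D_0=2\nu$ and $D_k=D_{k-1}-\lfloor D_{k-1}/r\rfloor+1$. The dimensions $D_0,\ldots,D_6$ are $90,69,53,41,32,25,20$, so
\begin{equation}\label{eq:dim}
D_R+rR\leq\nu-1 .
\end{equation}

\paragraph{Collisions.}
Let $h$ be a uniformly random $\F_2$-linear map from values, viewed as bit vectors, to $\F^{D_0}$. For $v\neq v'$, the difference $h(v)-h(v')$ is uniform in $\F^{D_0}$. For indices $i,j$ define
\[h_0^{i,j}=h,\qquad h_k^{i,j}=\Pi_{d_k(i,j)}\circ h_{k-1}^{i,j}\quad\text{for }k\in[1,R].\]
The function $h_k^{i,j}$ takes values in $\F^{D_k}$, and it depends on $i$ and $j$ only through their residues modulo $K^k$.

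A pair $(i,j)$ of non-blank entries is a \emph{$k$-collision} if $h_k^{i,j}(X[i])=h_k^{i,j}(Y[j])$. Every $(k-1)$-collision is a $k$-collision. A $k$-collision that is not a $(k-1)$-collision is \emph{born at level $k$}. Let $C_k$ be the number of $k$-collisions and $E_k$ the number of pairs born at level $k$. Then
\begin{equation}\label{eq:tel}
M(X,Y)\leq C_0=C_R-\sum_{k=1}^{R}E_k .
\end{equation}
We compute $C_R$ directly, one pair of residues and one hash value at a time (Algorithm~\ref{alg:main}, Lines 2--3).

\subsection{Subtracting the False Collisions}

Fix a level $k$, and set $B=K$ and $s=1$. List each residue class of $[0,N)$ modulo $K^{k-1}$ in increasing order and cut it into \emph{level-$k$ blocks} of $B$ consecutive members. Along a residue class, $\sigma_k$ runs cyclically through $[0,K)$, so the salts within a block are distinct.

Let $I$ be a block of $X$ and $J$ a block of $Y$. The function $h_{k-1}^{i,j}$ is the same for all $(i,j)\in I\times J$. Call it $f$, and write $x_i=f(X[i])$ and $y_j=f(Y[j])$.

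Suppose that $(i,j)\in I\times J$ is born at level $k$. Then $x_i-y_j$ is a non-zero vector in the kernel of $\Pi_{d_k(i,j)}$. Hence its tail is zero, each of its chunks is a multiple of $d_k(i,j)$, and some chunk is non-zero. Let $u$ be the index of the first non-zero chunk, and let $t\in\F\setminus\{0\}$ be the unique scalar with
\begin{equation}\label{eq:type}
x_i^{(u)}-y_j^{(u)}=t\,\big(\alpha_k(i)-\beta_k(j)\big).
\end{equation}
We call $(u,t)$ the \emph{type} of the pair. There are $\cO(q)$ possible types.

For each type $(u,t)$, the \emph{key array} of $(I,J)$ is the implicit array with the $2B$ entries
\[\big(\tail(x_i),\;x_i^{(u)}-t\,\alpha_k(i)\big)\ \text{ for } i\in I,\qquad
\big(\tail(y_j),\;y_j^{(u)}-t\,\beta_k(j)\big)\ \text{ for } j\in J.\]
Blank entries have blank keys. A key has $\cO(\log n)$ bits and is computed in $\tO(1)$ time. By~\eqref{eq:type}, every pair in $I\times J$ born at level $k$ with type $(u,t)$ is an equal pair of this array. We list the equal pairs and test each against the definition in $\tO(1)$ time (Lines 4--9).

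\begin{algorithm}[H]
\caption{\textsc{Main-Algo} (one run)}\label{alg:main}
\textbf{Input:} arrays $X$ and $Y$, padded to length $N$\\
\textbf{Output:} an integer that is at least $M(X,Y)$
\begin{algorithmic}[1]
\State draw $h$; \ $\mathit{count}\gets0$
\For{all $(a,b)\in[0,K^R)^2$ and $z\in\F^{D_R}$} \Comment{Congruences are modulo $K^R$}
  \State $\mathit{count}\gets\mathit{count}+|\{i\equiv a:h_R^{a,b}(X[i])=z\}|\cdot|\{j\equiv b:h_R^{a,b}(Y[j])=z\}|$
\EndFor
\For{$k=1,\ldots,R$}
  \For{all pairs $(I,J)$ of level-$k$ blocks and all types $(u,t)$}
    \State $Z\gets$ the key array of $(I,J)$ for type $(u,t)$ \Comment{Never stored}
    \For{every pair reported by \textsc{List-Pairs}$(Z,s)$}
      \If{it is a pair in $I\times J$ born at level $k$ with type $(u,t)$}
        \State $\mathit{count}\gets\mathit{count}-1$
      \EndIf
    \EndFor
  \EndFor
\EndFor
\State \Return $\mathit{count}$
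\end{algorithmic}
\end{algorithm}

\subsection{A Working Example}

We illustrate one level with toy parameters: the field is $\F_5$, and hash values have a single chunk of length $2$ and no tail. The salts are $\alpha(i)=(0,i)$ and $\beta(j)=(1,j)$, for $i,j\in\{0,1,2\}$. Let
\[x_0=x_1=x_2=y_0=(1,1),\qquad y_1=y_2=(3,3),\]
so that there are three true matches. The pair $(i,j)$ uses the direction $(-1,i-j)$, and thus the projection $(z_1,z_2)\mapsto z_2+(i-j)z_1$. The left table shows the projections of $x_i$ and $y_j$, which agree for five pairs. The right table shows the keys for $t=2$.
\begin{center}
\begin{tabular}{c|ccc}
 & $j=0$ & $j=1$ & $j=2$\\\hline
$i=0$ & $\mathbf{1,1}$ & $\mathbf{0,0}$ & $4,2$\\
$i=1$ & $\mathbf{2,2}$ & $1,3$ & $\mathbf{0,0}$\\
$i=2$ & $\mathbf{3,3}$ & $2,1$ & $1,3$
\end{tabular}\qquad\qquad
\begin{tabular}{c|ccc}
index & $0$ & $1$ & $2$\\\hline
$x_i-2\alpha(i)$ & $(1,1)$ & $(1,4)$ & $(1,2)$\\
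$y_j-2\beta(j)$ & $(4,1)$ & $(1,1)$ & $(1,4)$
\end{tabular}
\end{center}
The equal keys are those of the pairs $(i,j)=(0,1)$ and $(1,2)$, which are exactly the false matches. The four copies of the value $(1,1)$ have four different keys. For $t\in\{1,3,4\}$ all six keys are distinct. The output is $5-2=3$, although no true match was ever listed.

\subsection{Analysis}

The following theorem is obtained from the correctness (Lemma~\ref{lem:correct}), the time (Lemma~\ref{lem:time}), and the space (Lemma~\ref{lem:space}) of a single run.

\begin{theorem}\label{thm:main}
For any two arrays $X$ and $Y$ of length at most $n$, $M(X,Y)$ can be counted from above in $\tO(n^{2-1/45})$ time using $\tO(1)$ words.
\end{theorem}

\begin{lemma}\label{lem:correct}
A run never returns less than $M(X,Y)$. It returns $M(X,Y)$ if all calls of \textsc{List-Pairs} succeed and $h(X[i])\neq h(Y[j])$ for all non-blank entries with $X[i]\neq Y[j]$. The latter condition fails with probability at most $4^{-R}$.
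\end{lemma}
\begin{proof}
For $i\equiv a$ and $j\equiv b\pmod{K^R}$ we have $h_R^{i,j}=h_R^{a,b}$, so Lines 2--3 compute $C_R$. A pair born at level $k$ lies in exactly one pair of level-$k$ blocks and has exactly one type. It can therefore pass Line 8 in only one call of \textsc{List-Pairs}. That call reports it at most once, and exactly once if it succeeds. No other pair passes Line 8 at level $k$. By~\eqref{eq:tel}, the output is at least $C_0\geq M(X,Y)$, and it equals $C_0$ if all calls succeed.

The condition on $h$ says that $C_0=M(X,Y)$. By a union bound, it fails with probability at most $N^2/q^{2\nu}=4^{-R}$.
\end{proof}

Define the \emph{cost} of a run as the time of Lines 1--3 plus the time bounds of Lemma~\ref{lem:list} for all calls, including the $\tO(1)$ overhead per key and per reported pair. The cost depends only on the input and on $h$. It bounds the running time whenever all calls succeed.

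\begin{lemma}\label{lem:time}
The expected cost of a run is $\tO(N^2/q)=\tO(n^{2-1/45})$.
\end{lemma}
\begin{proof}
Line 3 is executed $K^{2R}q^{D_R}$ times and scans $2N/K^R$ entries each time. By~\eqref{eq:dim}, $K^Rq^{D_R}\leq q^{\nu-1}/2^R=N/q$, so this takes $\tO(N^2/q)$ time.

Now fix a key array and two of its non-blank entries, with input values $v$ and $v'$. Their salts differ: salts are distinct within a block, and $X$ and $Y$ use different halves of $\F^r$.
\begin{description}
\item[Case (a): $v=v'$.] The second components of the keys differ by $t$ times the difference of the salts. As $t\neq0$, the keys are different.
\item[Case (b): $v\neq v'$.] The function $f$ is $h$ followed by a surjective linear map that does not depend on $h$. Hence $f(v)-f(v')$ is uniform in $\F^{D_{k-1}}$. Equality of the keys prescribes its tail and its $u$th chunk, which are at least $2r$ coordinates. This has probability at most $q^{-2r}$.
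\end{description}
The array has $2K=q^r$ entries, so its expected number of equal pairs is below $1$. The bound of Lemma~\ref{lem:list} is linear in this number, so a call has expected cost $\tO(K^{3/2})$. There are $\cO(q\,(N/K)^2)$ calls. Their total expected cost is $\tO(qN^2/\sqrt K)=\tO(N^2/q)$, because $K=q^4/2$. Finally, $q=\Theta(n^{1/45})$.
\end{proof}

\begin{lemma}\label{lem:space}
A run uses $\tO(1)$ words.
\end{lemma}
\begin{proof}
The map $h$ is a matrix of $\cO(\log^2n)$ bits. The loop variables and counters take $\cO(1)$ words. Salts, projections, and keys are recomputed from these when needed. One call of \textsc{List-Pairs}, with $s=1$, is active at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Abort a run and return $\infty$ if its time exceeds ten times the bound of Lemma~\ref{lem:time}. By Markov's inequality, the cost exceeds this limit with probability at most $1/10$. There are polynomially many calls of \textsc{List-Pairs}, so we may assume that some call fails with probability at most $1/10$. By Lemma~\ref{lem:correct}, a run thus returns $M(X,Y)$ with probability at least $1-2/10-4^{-R}>1/2$, and it never returns less. Output the minimum over $\cO(\log n)$ independent runs.
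\end{proof}

\section{A Parameterized Algorithm}\label{sec:param}

With $s$ words, the naive algorithm gains a factor of $s$. We now show that \textsc{Main-Algo} can gain this factor too, and still keep an advantage polynomial in $n/s$.

\paragraph{Main Idea.}
We partition the values into $\tO(s)$ classes of $\cO(n/s)$ entries each, using random splitters as in blockwise suffix sorting~\cite{Kar}, and keep one counter per class. The hash function then only has to separate values within a class, so $q$ depends on $n/s$ instead of $n$. Blocks must now have more than $s$ entries, and so salts may repeat within a block. A random permutation of the input ensures that this creates only $\cO(s)$ equal pairs per key array in expectation, which Lemma~\ref{lem:list} handles at no extra cost.

\paragraph{Description.}
We may assume that $s$ is a power of two. Set $r=8$, $R=12$, and $\nu=180$. The dimensions $D_0,\ldots,D_{12}$ become
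\[360,\ 316,\ 278,\ 245,\ 216,\ 190,\ 168,\ 148,\ 131,\ 116,\ 103,\ 92,\ 82,\]
so~\eqref{eq:dim} still holds. Let $q\geq2$ be the smallest power of two with $\tau:=q^\nu/2^R\geq n/s$. Set $N=s\tau=\cO(n)$, $K=q^8/2$, and $B=sq^4$. All of these are powers of two, and $B$ divides $N/K^R$. \textsc{Parameterized-Algo} has three steps.
\begin{enumerate}
\item Sample $\Theta(s\log n)$ entries of $X$ and $Y$ uniformly, and call their non-blank values \emph{splitters}. In one scan, count the matches whose value is a splitter. From now on treat entries with such values as blank. The \emph{class} of any other value is the number of splitters smaller than it. If some class has more than $\tau$ entries in $X$ and $Y$ together, return $\infty$.
\item Pad both arrays to length $N$ and identify the indices with the field of size $N$. Permute each array implicitly by its own random map $i\mapsto ai+b$ with $a\neq0$. Run Algorithm~\ref{alg:main} with one variable $\mathit{count}$ per class. In Line 3, a single scan finds both factors for all classes, and each class receives its own product. In Line 6, the class of an entry is appended to its key. In Line 9, the counter of the pair's class is decremented.
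\item Perform Step 2 independently $\cO(\log n)$ times, with the same classes, and take the minimum result for each class. Return the sum of these minima and the count from Step 1.
\end{enumerate}
As before, a run that exceeds ten times the bound on its expected cost is aborted and gives $\infty$ for every class.

\begin{theorem}\label{thm:param}
For any two arrays $X$ and $Y$ of length at most $n$ and any $s\in[1,n]$, \textsc{Parameterized-Algo} counts $M(X,Y)$ from above in $\tO(n\,(n/s)^{1-1/180})$ time using $\tO(s)$ words.
\end{theorem}

\paragraph{Time Complexity.}
Step 1 takes $\tO(n)$ time, after which a class is found by binary search. An execution of Line 3 takes $\tO(N/K^R+s)=\tO(N/K^R)$ time. By~\eqref{eq:dim}, all executions together take $\tO(NK^Rq^{D_R})=\tO(N\tau/q)$ time.

Fix a key array. Each permutation maps two distinct indices to a uniformly random pair of distinct indices, and the two permutations are independent. Hence two given entries of the key array are non-blank and in the same class with probability at most $\tau/(N-1)\leq2/s$. As in Lemma~\ref{lem:time}, there are two kinds of equal pairs.
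\begin{description}
\item[Case (a): equal values.] The salts must be equal too. An entry shares its salt with at most $B/K$ others, so at most $B^2/K=2s^2$ pairs qualify. Each has equal values with probability at most $2/s$. This gives at most $4s$ equal pairs in expectation.
\item[Case (b): different values.] The classes must be equal. Given the permutations, the keys then agree with probability at most $q^{-16}$ over the choice of $h$. This gives at most $2B^2\cdot(2/s)\cdot q^{-16}\leq s$ equal pairs in expectation.
\end{description}
By Lemma~\ref{lem:list}, a call has expected cost $\tO(B^{3/2}/\sqrt s)=\tO(sq^6)$; note that $B\geq n^{1/45}$. There are $\cO(q\,(N/B)^2)=\cO(\tau^2/q^7)$ calls, of total expected cost $\tO(s\tau^2/q)=\tO(N\tau/q)$. Since $\tau=\Theta(n/s)$ and $q=\Theta(\tau^{1/180})$, the time bound follows.

\paragraph{Space Complexity.}
The splitters, the counters, and the active call of \textsc{List-Pairs} take $\tO(s)$ words. Everything else takes $\tO(1)$ words.

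\paragraph{Correctness.}
Consider the non-blank entries in sorted order. A class with more than $\tau$ entries contains $\tau$ consecutive unsampled ones. A fixed range of $\tau\geq n/s$ entries is missed with probability at most $(1-1/(2s))^{\Theta(s\log n)}$. By a union bound, w.h.p.\ Step 1 does not return $\infty$.

Fix a class, and apply the proof of Lemma~\ref{lem:correct} to the pairs with both entries in that class. Its counter never ends below its number of matches. It ends at exactly that number if the run is not aborted, all calls succeed, and $h$ is injective on the values of the class. The last condition fails with probability at most $\tau^2/q^{2\nu}=4^{-R}$. So each run is exact for this class with probability above $1/2$, and w.h.p.\ all the minima are exact. Every match either has a splitter value or lies within one class. This proves Theorem~\ref{thm:param}.\qed

\section{List Disjointness and Longest Common Substring}\label{sec:lcs}

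Throughout this section, either $s=1$ and $\delta=1/45$, or $s\in[1,n]$ is arbitrary and $\delta=1/180$.

\begin{theorem}\label{thm:ld}
There is a Las Vegas algorithm that, given arrays $X$ and $Y$ of length at most $n$, finds a pair $(i,j)$ with $X[i]=Y[j]$ or reports that none exists, in $\tO(n\,(n/s)^{1-\delta})$ time using $\tO(s)$ words.
\end{theorem}
\begin{proof}
Count $M(X,Y)$ from above by Theorem~\ref{thm:main} or~\ref{thm:param}. A result of $0$ proves that there is no match. Otherwise halve both arrays and count for the four pairs of halves, treating all other entries as blank. Descend into a pair with a non-zero result, and continue until single entries remain. Return them if they are equal. If they are not, or if the descent gets stuck, start again. No answer is ever wrong. An attempt makes $\cO(\log n)$ counts and gives an answer whenever all of them are exact, which holds w.h.p.
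\end{proof}

\begin{corollary}\label{cor}
For $\cO(\log n)$-bit integers, the following can be done using $\tO(1)$ words:
\begin{enumerate}
\item computing the second frequency moment of a length-$n$ array exactly, w.h.p., in $\tO(n^{2-1/45})$ time;
\item deciding element distinctness by a Las Vegas algorithm in $\tO(n^{2-1/45})$ time;
\item deciding, for any constant $k\geq2$, whether $k$ lists of length $n$ contain one element each with sum zero ($k$-SUM), by a Las Vegas algorithm in $\tO(n^{k-\lfloor k/2\rfloor/45})$ time.
\end{enumerate}
\end{corollary}
\begin{proof}
The second frequency moment of $X$ is $M(X,X)$. For element distinctness, split the array by each of the $\lceil\log n\rceil$ bits of the index in turn, and apply Theorem~\ref{thm:ld} to the two parts. For even $k$, apply it to two implicit arrays of length $n^{k/2}$: the sums over the first $k/2$ lists and the negated sums over the others, both shifted by the same amount to be non-negative. For odd $k$, try every element of one list and proceed likewise with the rest.
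\end{proof}

We now turn to LCS.

\begin{theorem}\label{thm:lcs}
A longest common substring of any two strings of total length $n$ can be found by a Las Vegas algorithm in $\tO(n^{2-1/46})$ time using $\tO(1)$ words and, for any $s\in[1,n]$, in $\tO(n\,(n/s)^{1-1/181})$ time using $\tO(s)$ words.
\end{theorem}

Long answers are handled by sparse suffix sorting (Lemma~\ref{lem:long}) and short ones by list disjointness (Lemma~\ref{lem:short}).

\begin{lemma}[{\cite[Theorem 1]{BGKK}}]\label{lem:long}
For any $s\in[1,n]$, LCS can be solved deterministically in $\cO(s)$ words and $\cO\big(\frac{n^2\log n\log^*n}{sL}+n\log n\big)$ time, where $L\geq1$ is the length of the answer.
\end{lemma}

\begin{lemma}\label{lem:short}
For any integer $\ell\in[1,n/s]$, there is a Las Vegas algorithm that finds a common substring of length $\ell$ or reports that none exists, in $\tO(n\,(n/s)^{1-\delta}\ell^{\delta})$ time using $\tO(s)$ words.
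\end{lemma}
\begin{proof}
Accessing one Karp-Rabin fingerprint of length $\ell$ takes $\cO(\ell)$ time. We offset this by splitting the problem into about $\ell$ instances, each about $\ell$ times shorter.

Let $\ell'\in[\ell,2\ell)$ be a power of two, and let $\mu=\Theta(\log n)$. Color the fingerprints with $\ell'$ colors by a $\mu$-wise independent hash function, which takes $\cO(\mu)$ words. Cut the starting positions of the length-$\ell$ fragments of each string into \emph{segments} of $\ell$ consecutive positions (the last may be shorter). A given segment has $\mu$ or more distinct fingerprints of a given color with probability at most $\binom{\ell}{\mu}\ell^{-\mu}\leq1/\mu!$. Thus w.h.p.\ this happens for no segment and no color. We check this one color at a time, in $\tO(n\ell)$ total time, and start again if the check fails.

For a color $\kappa$, let $X_\kappa$ be the implicit array with $\mu$ cells per segment of $S_1$. These cells hold the segment's distinct fingerprints of color $\kappa$, in order of first occurrence, followed by blanks. Define $Y_\kappa$ from $S_2$ in the same way. Both arrays have length $\tO(n/\ell)$. A cell, together with a fragment having that fingerprint, is computed by scanning its segment in $\tO(\ell)$ time using $\tO(1)$ words.

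Apply Theorem~\ref{thm:ld} to $X_\kappa$ and $Y_\kappa$ for every $\kappa$. Equal strings have the same fingerprint and color, so if there is no match, there is no common substring of length $\ell$. If a match is found, compare the two fragments letter by letter and return them if they are equal. Otherwise, which w.h.p.\ does not happen, start again with fresh randomness. The time is
\[\tO\Big(\ell\cdot\ell\cdot\frac n\ell\Big(\frac{n}{\ell s}\Big)^{1-\delta}\Big)=\tO\big(n\,(n/s)^{1-\delta}\ell^\delta\big).\]
This also covers the $\tO(n\ell)$ check, because $\ell\leq n/s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
Let $\varepsilon=\delta/(1+\delta)$ and $\lambda=\lfloor(n/s)^{\varepsilon}\rfloor$. Apply Lemma~\ref{lem:short} with $\ell=\lambda$. If it finds a common substring, then $L\geq\lambda$, and Lemma~\ref{lem:long} solves the problem in $\tO(n\,(n/s)^{1-\varepsilon})$ time. Otherwise $L<\lambda$, and we find $L$ and a witness by binary search with Lemma~\ref{lem:short}. Each of the $\cO(\log n)$ applications of that lemma takes
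\[\tO\big(n\,(n/s)^{1-\delta+\delta\varepsilon}\big)=\tO\big(n\,(n/s)^{1-\varepsilon}\big)\]
time. For $\delta=1/45$ we get $\varepsilon=1/46$, and for $\delta=1/180$ we get $\varepsilon=1/181$.
\end{proof}

\end{document}
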